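\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[$L^4$ estimates for semi-algebraic dispersion relations]
{Sharp $L^4$ Strichartz estimates for all semi-algebraic dispersion
relations on $\R\times\T$}
\author{Claude}
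\date{Autonomous unpublished manuscript}

\keywords{Strichartz estimate, waveguide manifold, semi-algebraic set,
Knapp example, decoupling, Zakharov--Kuznetsov equation}

\begin{abstract}
We prove that a semi-algebraic Fourier multiplier maps $L^2$ to $L^4$ on
$\R_t\times\R\times\T$ if and only if it passes Knapp's test, with
constants depending only on its complexity. We also determine, up to such
constants, the best $L^4$ Strichartz bound on $\R\times\T$ for every
semi-algebraic dispersion relation, weight and time interval. In
particular, the endpoint regularity is always attained. For the
Zakharov--Kuznetsov flow we obtain the exact range of the embedding
$X^{s,b}\hookrightarrow L^4$. The proof rests on a decoupling inequality
without loss for the Whitney decomposition of the complement of an
algebraic curve.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\T=\R/(2\pi\Z)$. A real function $\phi$ on $\R^2$ generates
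a unitary flow on $L^2(\R\times\T)$ by
\[
\widehat{U(t)f}(\xi,k)=e^{it\phi(\xi,k)}\widehat f(\xi,k),
\qquad(\xi,k)\in\R\times\Z.
\]
We study the Strichartz estimate
\begin{equation}\label{eq:str}
\norm{U(t)f}_{L^4([0,1]\times\R\times\T)}\lesssim\norm f_{H^s}
\end{equation}
and the embedding into $L^4$ of the space $X^{s,b}$ with norm
$\norm{\langle(\xi,k)\rangle^s\langle\tau-\phi\rangle^b\widehat u}_2$.

Takaoka and Tzvetkov \cite{TT} proved \eqref{eq:str} with $s=0$ for
$\phi=\xi^2+k^2$. For $\phi=\xi^2-k^2$, every $s>0$ was obtained in
\cite{BSTW}, and Deng, Fan and Zhao \cite{DFZ} reached $s=0$. For the
Zakharov--Kuznetsov phase $\xi(\xi^2+k^2)$, Farah and Molinet \cite{FM}
proved $X^{1/6,3/8}\hookrightarrow L^4$, Nowicki-Koth \cite{NK} treated
$s>0$, $b>1/2$, and Ba\c{s}ako\u{g}lu, Hu, Wang and Y{\i}lmaz
\cite{BHWY} recently reached $s=0$, $b>1/2$. Each of these endpoint
proofs uses an explicit formula for the resonance function. General
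surfaces are covered by the decoupling theorems of Li and Yang \cite{LY}
and of Guth, Maldague and Oh \cite{GMO}, but these lose a factor
$N^\varepsilon$ at frequency $N$. We solve the endpoint problem for all
semi-algebraic phases at once. This class contains all polynomials, the
Kadomtsev--Petviashvili phases $\xi^3\pm k^2/\xi$, and
$|(\xi,k)|^\alpha$ for rational $\alpha$.

A set is semi-algebraic of \emph{complexity at most $n$} if it is
described by a Boolean combination of at most $n$ polynomial inequalities
of degree at most $n$. The coefficients are unrestricted. The complexity
of a function is that of its graph. A \emph{weight} of complexity at most
$n$ is a product $\prod_{j\le n}|g_j|^{s_j}$, where the $g_j$ are real
functions of complexity at most $n$ and $s_j\in[-n,n]$. It is taken to be
zero wherever some $g_j$ vanishes.

By a \emph{parallelogram} and a \emph{box} we mean sets of the form
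\begin{equation}\label{eq:box}
\begin{aligned}
R&=\{(\xi,\eta)\in\R^2:|\eta-k_0|\le B,\
|\xi-\xi_0-\sigma(\eta-k_0)|\le A\},\\
P&=\{(\tau,z)\in\R\times R:|\tau-\ell(z)|\le L\},
\end{aligned}
\end{equation}
where $k_0\in\Z$, $\xi_0,\sigma\in\R$, $A,L>0$, $B\ge0$, and $\ell$ is
affine. They are measured in $\R\times\Z$ and $\R^2\times\Z$, so that
$|R|=2A(2\lfloor B\rfloor+1)$ and $|P|=2L|R|$. We call $R$
\emph{$L$-flat} if $|\phi-\ell|\le L$ on $R$ for some affine $\ell$.

\begin{theorem}\label{thm:mult}
Let $m$ be a weight on $\R^3$ of complexity at most $n$. On
$\R_t\times\R\times\T$,
\begin{equation}\label{eq:mult}
\norm{m(D)}_{L^2\to L^4}\sim_n
\mathcal K(m):=\sup_{P\ \mathrm{box}}
|P|^{-1/4}\norm m_{L^2(P\cap(\R^2\times\Z))}.
\end{equation}
In particular, one side is finite if and only if the other is.
\end{theorem}

\begin{theorem}\label{thm:str}
Let $\phi$ be a real function and $\omega$ a weight on $\R^2$, both of
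complexity at most $n$. For $2<p\le4$ and $T>0$,
\begin{equation}\label{eq:main}
\sup_{\norm f_2=1}\norm{U(t)\omega(D)f}_{L^p([0,T]\times\R\times\T)}
\sim_{n,p}T^{1/p}\sup_R\Big(|R|^{\frac12-\frac1p}\inf_R\omega\Big),
\end{equation}
where $R$ runs over the $T^{-1}$-flat parallelograms.
\end{theorem}

Thus Knapp's example is the only obstruction, without any assumption on
curvature. The corresponding statement on $\T^2$ is false. There the flat
sets of $\xi^2+k^2$ contain $O(1)$ lattice points, whereas the $L^4$
constant at frequency $N$ is of size $(\log N)^{1/4}$; see \cite{TT,HK}.
We do not treat $p>4$.

\begin{corollary}\label{cor:gen}
Let $\phi$ be semi-algebraic of complexity at most $n$.
\begin{enumerate}
\item[(a)] If \eqref{eq:str} holds for every $s>s_0$, then it holds for
$s=s_0$.
\item[(b)] For $T>0$, put
$\omega=\min\{|\det D^2\phi|,T^{-1}|\phi_{\xi\xi}|\}^{1/8}$, and
$\omega=0$ at points near which $\phi$ is not $C^2$. Then
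$\norm{U(t)\omega(D)f}_{L^4([0,T]\times\R\times\T)}\lesssim_n\norm f_2$.
\item[(c)] Let $\phi$ be a polynomial of degree $d\ge2$ with principal
part $\phi_d$. If $\phi_d(1,0)\ne0$ and no real linear factor of $\phi_d$
has multiplicity greater than $d/2$, then \eqref{eq:str} holds with
$s=0$. For $\phi=\phi_d$ these conditions are necessary.
\end{enumerate}
\end{corollary}

Part (c) contains the three endpoint estimates of \cite{TT,DFZ,BHWY}.
The next result improves the embeddings of \cite{FM,NK,BHWY} to the
optimal range.

\begin{corollary}\label{cor:ZK}
For $\phi=\xi(\xi^2+k^2)$, the embedding
$X^{s,b}\hookrightarrow L^4(\R_t\times\R\times\T)$ holds if and only if
\[
s\ge0,\qquad b\ge\tfrac14,\qquad s+3b\ge\tfrac54.
\]
In particular, $X^{0,5/12}\hookrightarrow L^4$.
\end{corollary}

In Euclidean space, testing conditions such as \eqref{eq:mult} and their
relation to affine curvature were studied by Oberlin; see \cite{Ob,Gr}.
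Sharp $L^2$ restriction theorems for degenerate surfaces in $\R^3$ are due
to Ikromov and M\"uller \cite{IM}. Estimates with the weight
$|\det D^2\phi|^{1/8}$ were proved for homogeneous polynomials in
\cite{CKZ}, and with an $\varepsilon$-loss for smooth surfaces in
\cite{Li}.

The proof has three steps. We first cut frequency space into patches on
which the Hessian of $\phi$, its determinant and the weights are
essentially constant. The idea of such a decomposition comes from
\cite{LY}. The new difficulty is that the patches accumulate on algebraic
curves at infinitely many scales, and nothing may be lost in summing them.
Proposition~\ref{prop:curve} deals with this by extending Fefferman's
biorthogonality argument \cite{Fe} to all scales simultaneously.

We then prove the sharp estimate on one patch. As in \cite{DFZ,BHWY}, we
pair the Fourier factors differently on different parts of the interaction
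set and apply the mixed-measure lemma of \cite{DWWZ}. A partial Legendre
transform takes the place of the formula for the resonance function.
Finally, we sum over modulations by Hardy's inequality.

Section~\ref{sec:pre} collects the basic tools. The two theorems are
proved in Section~\ref{sec:proof}, and the corollaries in
Section~\ref{sec:cor}.

\subsection{Notation}
Frequencies are written $\zeta=(\tau,z)$ and $z=(\xi,\eta)$. The lines
$\eta=k\in\Z$ are called \emph{rows}, and the intersection of a set with a
row is a \emph{section}. For planar sets, $|E|$ is the measure of
$E\cap(\R\times\Z)$ and $|E|_{\R^2}$ is the area. We write $u_E$ for the
Fourier projection of $u$ to $E$, identifying a planar set $E$ with
$\R\times E$. Powers of $2\pi$ are suppressed, $L/0=\infty$, and $\D_M$ is
the open complex disc of radius $M$ about $0$.

Implicit constants may depend on $n$ and $p$. We freely use the basic
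facts of semi-algebraic geometry \cite{vdD}. In particular, an object
defined by a first-order formula of bounded length from objects of bounded
complexity has bounded complexity, uniformly in all real parameters.
Derivatives of semi-algebraic functions are set equal to zero where they
do not exist.

\section{Preliminaries}\label{sec:pre}

\subsection{Fourier reduction}
Call $u$ \emph{positive} if $F=\widehat u\ge0$. In that case
\begin{equation}\label{eq:quad}
\norm u_4^4=\norm{F*F}_2^2
=\int_{\zeta_1+\zeta_3=\zeta_2+\zeta_4}\prod_{j=1}^4F(\zeta_j).
\end{equation}
Replacing $\widehat u$ by $|\widehat u|$ does not decrease $\norm u_4$. In
proving upper bounds we may therefore take $u$ positive, and by monotone
convergence $F$ bounded with bounded support. For positive $u$, the norm
$\norm{u_E}_4$ increases with $E$. The \emph{sides} of a quadruple in
\eqref{eq:quad} are the pairs $12$, $23$, $34$, $41$, and the integral is
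invariant under the eight symmetries of this cycle. The part with
$\zeta_j\in E_j$ equals
$\int u_{E_1}\overline{u_{E_2}}u_{E_3}\overline{u_{E_4}}$.

Suppose that $F$ is supported in
\[
S(E,L)=\{(\tau,z):z\in E,\ |\tau-\phi(z)|\le2L\}.
\]
We use two pairings. The Cauchy--Schwarz inequality in $F*F$ gives
\begin{equation}\label{eq:sum}
\norm u_4^4\lesssim L\norm u_2^4\,\sup_{v,c}
|\{z\in E\cap(v-E):|\phi(z)+\phi(v-z)-c|\le4L\}|.
\end{equation}
Next, let $\Sigma\subset E^4$ be invariant under
$(z_1,z_2,z_3,z_4)\mapsto(z_4,z_3,z_2,z_1)$. Since
$2\prod F(\zeta_j)\le F(\zeta_1)^2F(\zeta_2)^2+F(\zeta_3)^2F(\zeta_4)^2$,
the contribution of $\Sigma$ to \eqref{eq:quad} is
\begin{equation}\label{eq:diff}
\lesssim L\norm u_2^4\sup_{z_1\ne z_2,\ c}
|\{z:(z_1,z_2,z,z+v)\in\Sigma,\ |\phi(z+v)-\phi(z)-c|\le8L\}|,
\end{equation}
where $v=z_1-z_2$.

\begin{definition}
A countable family of disjoint sets $E$ \emph{decouples} if
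$\norm u_4^2\lesssim\sum_E\norm{u_E}_4^2$ for every positive $u$ with
Fourier support in their union.
\end{definition}

The property survives passing to subsets, cutting each set into $O(1)$
parts, and taking the union of $O(1)$ families. It also survives replacing
each set by a partition that decouples with a uniform constant.

\begin{lemma}\label{lem:lac}
For any real affine function $\ell$ on $\R^3$, the sets
$\{2^j\le\ell<2^{j+1}\}$, $j\in\Z$, decouple with an absolute constant.
The same holds with the inequalities $2^j<\ell\le2^{j+1}$.
\end{lemma}

\begin{proof}
Write $u^2=\sum_ju_j(u_j+2u_{<j})$. The $j$th term has Fourier support in
$\{2^j\le2\ell(\zeta/2)\le2^{j+2}\}$. Orthogonality and positivity give
$\norm u_4^4\lesssim\norm u_4^2\sum_j\norm{u_j}_4^2$.
\end{proof}

\subsection{Measure estimates}

\begin{lemma}[{\cite[Lemma 4.2]{DWWZ}}]\label{lem:mixed}
Every bounded set $E\subset\R^2$ of bounded complexity satisfies
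\[
|E|\lesssim|E|_{\R^2}+\sup_{k\in\Z}|\{\xi:(\xi,k)\in E\}|.
\]
\end{lemma}

\begin{lemma}\label{lem:sub}
Let $f$ be $C^2$ near a set $J\subset\R$, and suppose $|f-c|\le L$ on $J$.
If $J$ has bounded complexity and $|f'|\ge\delta$ on $J$, then
$|J|\lesssim L/\delta$. If $|f''|\ge\alpha$ on an interval containing $J$,
then $|J|\lesssim(L/\alpha)^{1/2}$.
\end{lemma}

\begin{proof}
In the first case $J$ is a union of $O(1)$ intervals, and the mean value
theorem applies on each. In the second case $\{|f'|<\delta\}$ is an
interval of length at most $2\delta/\alpha$, and $f$ is monotone on either
side of it. Take $\delta=(\alpha L)^{1/2}$.
\end{proof}

\subsection{Semi-algebraic functions}
Let $\Gamma$ be an invertible affine map of $\R^d$, $d\in\{1,2\}$, and let
$M\ge2$. A function $g$ is \emph{$M$-regular for $\Gamma$} if
$g\circ\Gamma$ agrees on $(-M,M)^d$ with a holomorphic function $G$ on
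$\D_M^d$ such that
\[
|G(w)-G(w')|\le M^{-1}|G(w')|\qquad(w,w'\in\D_M^d).
\]
The case $G\equiv0$ is allowed. Regularity \emph{on an interval} $I$
refers to an affine map of $[-1,1]$ onto $\overline I$.

\begin{lemma}\label{lem:reg}
Given $O(1)$ functions of bounded complexity on $\R^d$, there is a nonzero
real polynomial $Q$ of bounded degree with the following property. For
every $M$ there is $M'=M'(M,n)$ such that all the functions are
$M$-regular for $\Gamma$ whenever $Q\circ\Gamma$ has no zeros in
$\D_{M'}^d$.
\end{lemma}

\begin{proof}
It suffices to treat one function $g$. Its graph lies in the zero set of a
nonzero polynomial $\mathcal P(z,t)$ of bounded degree, which we take
square-free and divisible by $t$. Let $Q$ be the product of its leading
coefficient in $t$, its discriminant in $t$, and a nonzero polynomial of
bounded degree vanishing at the discontinuities of $g$.

If $Q\circ\Gamma\ne0$ on $\D_{M'}^d$, the roots of
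$\mathcal P(\Gamma w,\cdot)$ are holomorphic there and everywhere distinct.
By continuity, $g\circ\Gamma$ agrees at real points with one root $G$.
Since $0$ is a root, $G$ is either identically zero or has no zeros.
Consider the second case, and put $q=\deg\mathcal P+1$. If $G=G(0)$ at $q$
points of a complex line through $0$, then the constant $G(0)$ is a root
along that line, so $G$ is constant on it. Otherwise $(G/G(0))^{1/q}$
omits $0$ and some $q$th root of unity on that line. Schottky's theorem
thus gives $|G|\lesssim|G(0)|$ on $\D_{M'/2}^d$. By the Schwarz lemma,
$|G-G(0)|\lesssim(M/M')|G(0)|$ on $\D_M^d$, and we take $M'$ large.
\end{proof}

\begin{lemma}\label{lem:1d}
Given $M$ and $O(1)$ functions of bounded complexity on $\R$, the
complement of $O(1)$ points can be partitioned into bounded half-open
intervals $I$ on which all the functions are $M$-regular. The strips
$I\times\R$, and likewise $\R\times I$, decouple with constant $O_M(1)$.
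\end{lemma}

\begin{proof}
Let $Z$ consist of $0$ and the real parts of the zeros of $Q$. Partition
the points $x\notin Z$ according to the nearest $c\in Z$, the sign of
$x-c$, and the dyadic size of $|x-c|$. Cut each resulting interval into
$\lceil M'\rceil$ equal parts, and apply Lemmas~\ref{lem:reg} and
\ref{lem:lac}.
\end{proof}

We also need the preparation theorem. The uniformity below follows by
treating the coefficients of the defining polynomials as additional
variables.

\begin{lemma}[{\cite[Theorem 2.1]{DS}}]\label{lem:prep}
Let $g_1,\dots,g_n$ have bounded complexity on $\R^3$. Then $\R^3$ is a
union of $O(1)$ sets of bounded complexity, on each of which
\[
|g_j(\tau,z)|\sim|a_j(z)|\,|\tau-\phi(z)|^{r_j}
\qquad(1\le j\le n,\ \tau\ne\phi(z)).
\]
Here $\phi,a_j$ are functions of bounded complexity and $r_j=O(1)$ are
rational, all depending on the set.
\end{lemma}

\section{Proof of the main theorems}\label{sec:proof}

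\subsection{Decoupling near a curve}

\begin{proposition}\label{prop:curve}
Let $\gamma$ be $C^2$ on a bounded half-open interval $I_0$, with
$0<c/2\le|\gamma''|\le2c$. Put $d(z)=\xi-\gamma(\eta)$. As $I$ runs over
the dyadic subintervals of $I_0$, the sets
\[
W_I=\{z:\eta\in I,\ \tfrac14c|I|^2<|d(z)|\le c|I|^2\}
\]
decouple with an absolute constant.
\end{proposition}

\begin{proof}
It suffices to consider a finite family $\mathcal I$ of intervals. Write
$u_I=u_{W_I}$, and for $\cG\subset\mathcal I$ put
\[
u_\cG=\sum_{I\in\cG}u_I,\qquad\mu(\cG)=\sum_{I\in\cG}\norm{u_I}_4^2.
\]
Let $\mathcal D\ge1$ be the least constant such that
$\norm{u_\cG}_4\le\mathcal D\mu(\cG)^{1/2}$ for all positive $u$ and all
$\cG$. It is finite by the triangle inequality. We show that
$\norm u_4^4\lesssim\mathcal D^3$ when $u=u_{\mathcal I}$ and
$\mu(\mathcal I)=1$. This gives $\mathcal D\lesssim1$.

Consider a quadruple in \eqref{eq:quad} with $z_i\in W_{I_i}$, and set
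\[
a=|\eta_1-\eta_2|=|\eta_4-\eta_3|,\qquad
b=|\eta_1-\eta_4|=|\eta_2-\eta_3|.
\]
By symmetry we may assume that $\lambda=|I_1|$ is the largest of the four
lengths and that $a\le b$. The alternating sum of the $\gamma(\eta_i)$ is
a double integral of $\gamma''$, so
\begin{equation}\label{eq:ab}
\tfrac12cab\le|d(z_1)-d(z_2)+d(z_3)-d(z_4)|\le2cab.
\end{equation}
Hence $ab\le8\lambda^2$ and $a\le3\lambda$. If $K_i\supset I_i$ is the
dyadic interval of length $\lambda$, then
\begin{equation}\label{eq:near}
\dist(K_1,K_2)\le3\lambda,\qquad\dist(K_3,K_4)\le3\lambda.
\end{equation}
Write $\cT(K)=\{I\in\mathcal I:I\subset K\}$.

\smallskip
\noindent\textbf{Case 1: $|I_i|\ge\lambda/4$ for some $i\ne1$.}
Fix $\lambda$, $i$ and $K_1,\dots,K_4$, and apply H\"older's inequality.
The factors with indices $1$ and $i$ involve at most seven intervals each,
and we use the triangle inequality on them. The other two have norms at
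most $\mathcal D\mu(\cT(K_j))^{1/2}$. Summing over \eqref{eq:near} by
Cauchy--Schwarz gives
$O(\mathcal D^2\mu(\{I:\lambda/4\le|I|\le\lambda\}))$. The sum over
$\lambda$ is $O(\mathcal D^2)$.

\smallskip
\noindent\textbf{Case 2: $|I_i|\le\lambda/8$ for all $i\ne1$.}
Now $d(z_1)$ dominates in \eqref{eq:ab}, so $ab\sim\lambda^2$. Choose
$\delta\in2^\Z|I_0|$ with $4\delta\le b<8\delta$. Then
\begin{equation}\label{eq:a}
\lambda\le C\delta,\qquad a\sim\lambda^2/\delta.
\end{equation}
A \emph{$\delta$-cluster} is either a nonempty family $\cT(K)$ with
$|K|=\delta$, or a singleton $\{I\}$ with $\delta<|I|\le C\delta$. Each
$I_i$ lies in a unique $\delta$-cluster $\cG_i$, and any one of these
clusters determines the others up to $O(1)$ choices.

Write $\cG\sim_\delta\cG'$ if $\delta\le\diam(I\cup I')\le(2C+10)\delta$
for all $I\in\cG$ and $I'\in\cG'$. The choice of $\delta$ gives
$\cG_1\sim_\delta\cG_4$ and $\cG_2\sim_\delta\cG_3$. A pair $(I,I')$ occurs
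in this way for only $O(1)$ values of $\delta$, and therefore
\begin{equation}\label{eq:pairs}
\sum_\delta\sum_{\cG\sim_\delta\cG'}\mu(\cG)\mu(\cG')\lesssim1.
\end{equation}

Fix $\delta$ and the four clusters. Put
$V=u_{\cG_4}\overline{u_{\cG_3}}$ and
\[
\Pi_\lambda=\sum_{\substack{I\in\cG_1\\|I|=\lambda}}\
\sum_{\substack{|K|=\lambda\\\dist(K,I)\le3\lambda}}
u_I\,\overline{u_{\cG_2\cap\cT(K)}}.
\]
By H\"older and Cauchy--Schwarz,
\[
\norm{\Pi_\lambda}_2^2\lesssim
\mathcal D^2\mu(\{I\in\cG_1:|I|=\lambda\})\,\mu(\cG_2).
\]
Let $V_\lambda$ be the Fourier projection of $V$ to the range
$|\eta|\sim\lambda^2/\delta$ given by \eqref{eq:a}. These ranges overlap
boundedly as $\lambda$ varies. By positivity, the contribution of the four
clusters is at most
\[
\sum_\lambda\langle\Pi_\lambda,V_\lambda\rangle
\lesssim\Big(\sum_\lambda\norm{\Pi_\lambda}_2^2\Big)^{1/2}\norm V_2
\lesssim\mathcal D^3\prod_{i=1}^4\mu(\cG_i)^{1/2}.
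\]
The product is at most $\mu(\cG_1)\mu(\cG_4)+\mu(\cG_2)\mu(\cG_3)$. By
\eqref{eq:pairs}, Case~2 contributes $O(\mathcal D^3)$.
\end{proof}

\subsection{Decomposition into patches}
From now on we use affine maps of the form
\begin{equation}\label{eq:Gamma}
\Gamma(w_1,w_2)=(\xi_0+Aw_1+\sigma Bw_2,\ \eta_0+Bw_2),\qquad A,B>0.
\end{equation}
They multiply areas by $AB$ and horizontal lengths by $A$. Fix a
sufficiently small absolute constant $\varepsilon_0>0$.

\begin{definition}
Let $\psi=\phi\circ\Gamma$, and put
\[
\Lambda=\norm{D^2\psi(0)}_{\mathrm{op}},\qquad h=|\det D^2\psi(0)|,\qquad
\alpha=|\partial_1^2\psi(0)|.
\]
The map $\Gamma$ is \emph{good} if $\psi$ is smooth on $\{|w|\le100\}$ and
satisfies there
\begin{equation}\label{eq:good}
\begin{gathered}
\norm{D^2\psi-D^2\psi(0)}+\norm{D^3\psi}\le\varepsilon_0\Lambda,\qquad
|\partial_1^2\psi-\partial_1^2\psi(0)|\le\varepsilon_0\alpha,\\
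|\det D^2\psi-\det D^2\psi(0)|+|\nabla\det D^2\psi|\le\varepsilon_0h.
\end{gathered}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:patches}
Let $\phi$ and $O(1)$ further functions $g_j$ have bounded complexity on
$\R^2$. Up to a null set, $\R\times\Z$ has a partition that decouples,
each member $E$ of which is of one of the following kinds.
\begin{enumerate}
\item[(a)] $E$ lies in a compact segment $E^*$ of a row, along which
$\phi$ is smooth.
\item[(b)] $E\subset\Gamma([-1,1]^2)$ for a good $\Gamma$. We then put
$E^*=\Gamma([-3,3]^2)$.
\end{enumerate}
In both cases, if $g$ is $\phi_{\xi\xi}$ or one of the $g_j$, then
\begin{equation}\label{eq:const}
|g(z)-g(z')|\le\tfrac1{10}|g(z')|\qquad(z,z'\in E^*).
\end{equation}
\end{proposition}

\begin{proof}
Let $M$ be a large absolute constant. Take $Q$ and $M'$ from
Lemma~\ref{lem:reg} for the functions
\begin{equation}\label{eq:list}
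\phi,\quad\phi_{\xi\xi},\quad\det D^2\phi,\quad g_j.
\end{equation}

\noindent\textbf{Step 1: horizontal strips.}
Multiplying $Q$ by $\xi$, we may assume that it depends on $\xi$. For real
$\eta$ at which the leading coefficient $q(\eta)$ is nonzero, write
\[
Q(\xi,\eta)=q(\eta)\prod_j\big(\xi-\gamma_j(\eta)-i\beta_j(\eta)\big).
\]
With the roots ordered lexicographically, the real functions
$\gamma_j,\beta_j$ have bounded complexity. By Lemma~\ref{lem:1d}, we may
decouple into $O(1)$ rows and into strips $\R\times I$ such that $q$,
$\gamma_j$, $\beta_j$, $\gamma_j-\gamma_{j'}$ and $\gamma_j''$ are all
$100$-regular on $I$. On each of those rows, Lemma~\ref{lem:1d} in the
variable $\xi$ gives sets of kind (a). For a strip, the factorisation of
$Q$ extends to complex $\eta$ within $50|I|$ of the centre of $I$, and $q$
has no zeros there.

\smallskip
\noindent\textbf{Step 2: Whitney decomposition.}
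Split a strip into $O(1)$ parts according to the index minimising
$|\xi-\gamma_j(\eta)|$. Consider one part. Call its curve $\gamma$, put
$d=\xi-\gamma(\eta)$, and let $c$ be the value of $|\gamma''|$ at the
centre of $I$. The set $d=0$ is null. On $\{0<|d|\le c|I|^2\}$ apply
Proposition~\ref{prop:curve}. On $\{|d|>c|I|^2\}$, replacing $\gamma$ by
its tangent at the centre of $I$ changes $d$ by at most $|d|/4$, so
Lemma~\ref{lem:lac} applies. In either case we decouple into sets on which
\[
\eta\in J\subset I,\qquad|d|\sim\rho,\qquad c|J|^2\lesssim\rho,
\]
for some interval $J$ and some $\rho>0$.

Let $\varepsilon$ be small in terms of $M'$. Cut each such set into
$O_\varepsilon(1)$ parts on which $\eta$ and $d$ vary by at most
$\varepsilon|J|$ and $\varepsilon\rho$. In one part choose a point
$z_0=(\xi_0,\eta_0)$, and define $\Gamma$ by $A=2\varepsilon\rho$,
$B=\varepsilon|J|$ and $\sigma=\gamma'(\eta_0)$. By Taylor's formula the
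part lies in $\Gamma([-1,1]^2)$, and on $\Gamma(\D_{M'}^2)$,
\[
|d-d(z_0)|\le M'A+c(M'B)^2\le\tfrac1{10}|d(z_0)|.
\]
Each factor of $Q$ can be written as $d+(\gamma-\gamma_j)-i\beta_j$. By the
choice of $\gamma$, its modulus at $z_0$ is at least
$\max\{|d|,\frac12|\gamma-\gamma_j|,|\beta_j|\}$. On $\Gamma(\D_{M'}^2)$
each of the three terms changes by at most a tenth of its modulus at
$z_0$. Hence $Q\circ\Gamma$ has no zeros in $\D_{M'}^2$, and the functions
\eqref{eq:list} are $M$-regular for $\Gamma$.

\smallskip
\noindent\textbf{Step 3: the full Hessian.}
Let $\psi=\phi\circ\Gamma$. Apply Lemma~\ref{lem:1d} in the variable $w_2$
to the functions $1$, $\partial_1\partial_2\psi(0,w_2)$ and
$\partial_2^2\psi(0,w_2)$, each cut off to $[-1,1]$. This decouples the
part further. The $O(1)$ exceptional values give sets of kind (a). If one
of the intervals meets $[-1,1]$, then its open $M$-fold dilate lies in
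$[-1,1]$. Rescale this interval to $[-1,1]$, and again call the resulting
objects $\Gamma$ and $\psi$. The functions \eqref{eq:list} remain
$M$-regular, and the two derivatives above are now $M$-regular as well.

Differentiate the identity
\[
\psi(w)=\psi(0,w_2)+w_1\partial_1\psi(0,w_2)
+\int_0^{w_1}(w_1-t)\,\partial_1^2\psi(t,w_2)\,dt
\]
twice. On $\D_{M/2}^2$, Cauchy's estimates give
\[
|\partial_1\partial_2^2\psi(0,w_2)|+|\partial_1^2\partial_2\psi|
\le C\Lambda M^{-2},\qquad
|\partial_1^2\partial_2^2\psi|\le C\Lambda M^{-3},
\]
with $C$ absolute. It follows that
$\norm{D^2\psi-D^2\psi(0)}\le C'\Lambda/M$ on $\D_{M/2}^2$. Moreover,
$\partial_1^2\psi$ and $\det D^2\psi$ are constant multiples of
$\phi_{\xi\xi}\circ\Gamma$ and $(\det D^2\phi)\circ\Gamma$. For large $M$,
Cauchy's estimates now yield \eqref{eq:good}.
\end{proof}

\subsection{The estimate on one patch}

\begin{proposition}\label{prop:local}
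Let $E$ be a nonempty set from Proposition~\ref{prop:patches}, and let
$L>0$. There is an $L$-flat parallelogram $R_{E,L}\subset E^*$ such that
\begin{equation}\label{eq:local}
\norm u_4^4\lesssim L|R_{E,L}|\,\norm u_2^4
\end{equation}
whenever $\widehat u$ is supported in $S(E,L)$. Moreover, for $z\in E$,
\begin{equation}\label{eq:size}
|R_{E,L}|\lesssim L|\det D^2\phi(z)|^{-1/2}
+L^{1/2}|\phi_{\xi\xi}(z)|^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
If $E$ is of kind (a), then $E^*$ contains an $L$-flat segment of length
comparable to $\min\{|E^*|,(L/|\phi_{\xi\xi}|)^{1/2}\}$. The claim follows
from \eqref{eq:sum} and Lemma~\ref{lem:sub}.

For $E$ of kind (b), put
\[
\kappa_1=\min\{1,(L/\alpha)^{1/2}\},\quad
\kappa_2=\min\{1,(L/\Lambda)^{1/2},Lh^{-1/2}\},\quad
K=A\kappa_1+AB\kappa_2.
\]
Then $K$ is bounded by the right side of \eqref{eq:size}. We shall find
$R_{E,L}$ with $|R_{E,L}|\sim K$, and prove
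\begin{equation}\label{eq:LK}
\norm u_4^4\lesssim LK\norm u_2^4
\end{equation}
with $E$ enlarged to $\Gamma([-1,1]^2)$. If $\Lambda=0$, then $\psi$ is
affine and both claims are immediate.

Otherwise, the claims are invariant under
$(\tau,z)\mapsto(c\tau+\ell(z),z)$. We may thus assume that $\Lambda=1$,
that $\nabla\psi(0)=0$, and that $D^2\psi(0)=\operatorname{diag}(1,\pm h)$
in coordinates $(X,Y)$ obtained from $(w_1,w_2)$ by a rotation. Here
$h\le1$.

Put $\theta=\psi_X$. By \eqref{eq:good}, the map $(X,Y)\mapsto(\theta,Y)$
is $C^1$-close to the identity. We can therefore write $X=\cX(\theta,Y)$
and $\psi_Y=G(\theta,Y)$ for $|\theta|,|Y|\le10$. The chain rule gives
\[
\cX_\theta=\frac1{\psi_{XX}},\qquad
G_\theta=-\cX_Y=\frac{\psi_{XY}}{\psi_{XX}},\qquad
G_Y=\frac{\det D^2\psi}{\psi_{XX}}.
\]
In particular $\cX_{YY}=-\partial_\theta G_Y$, and \eqref{eq:good} implies
\begin{equation}\label{eq:leg}
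|\cX_\theta-1|+|\cX_Y|+|G_{\theta\theta}|\le C\varepsilon_0,\qquad
\big||G_Y|-h\big|+|\cX_{YY}|\le C\varepsilon_0h,
\end{equation}
with $C$ absolute.

\smallskip
\noindent\textbf{Step 1: the flat parallelogram.}
Multiplying $L$ by a constant changes $K$ by a bounded factor, and
parallelograms can be shrunk horizontally. It is thus enough to find an
$O(L)$-flat one of measure $\gtrsim K$. Take $z_0\in E$, and let
$(X_0,Y_0)$ and $\theta_0$ be its coordinates. A segment of length
$A\kappa_1$ about $z_0$ in its row is $O(L)$-flat.

Next put $r_1=\min\{1,L^{1/2}\}$ and $r_2=\min\{1,(L/h)^{1/2}\}$, so that
$r_1r_2=\kappa_2$. Consider the set
\[
|Y-Y_0|\le r_2,\qquad|X-X_0-\cX_Y(\theta_0,Y_0)(Y-Y_0)|\le r_1,
\]
which lies within distance $2$ of $(X_0,Y_0)$. On it
$|X-\cX(\theta_0,Y)|\lesssim r_1+hr_2^2\lesssim r_1$. Taylor's formula in
$X$ gives
\[
\psi(X,Y)=\theta_0X+g(Y)+O(r_1^2),\qquad
g(Y)=\psi(\cX(\theta_0,Y),Y)-\theta_0\cX(\theta_0,Y).
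\]
Since $g''=G_Y=O(h)$, the function $\psi$ is within $O(L)$ of an affine
function on this set. Its image under $\Gamma$ contains an ellipse centred
at $z_0$ of area $\gtrsim AB\kappa_2$, and hence a parallelogram $R$ as in
\eqref{eq:box}, centred at $z_0$, of comparable area. Finally
$|R|\ge\frac12|R|_{\R^2}$. The larger of $R$ and the segment has measure
$\gtrsim K$.

\smallskip
\noindent\textbf{Step 2: the first pairing, for $L\ge h$.}
Here $\kappa_2=\min\{1,L^{1/2}\}$. In the coordinates $w$, the function in
\eqref{eq:sum} is $\psi(w)+\psi(v-w)$, on a convex set. Its second
derivatives in $X$ and in $w_1$ have modulus at least $1$ and $\alpha$,
respectively. By Lemma~\ref{lem:sub}, the set in \eqref{eq:sum} has area
$O(AB\kappa_2)$ and sections of length $O(A\kappa_1)$.
Lemma~\ref{lem:mixed} gives \eqref{eq:LK}.

\smallskip
\noindent\textbf{Step 3: the second pairing, for $L<h$.}
Here $\kappa_2=Lh^{-1/2}$. Let $\Phi=(\theta,h^{1/2}Y)$, measured in the
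maximum norm. For a quadruple in \eqref{eq:quad}, let $\Phi_1,\dots,\Phi_4$
be its values and $\Delta$ their diameter. By \eqref{eq:leg} and the bound
$h|Y_i-Y_1|^2\le3\Delta$,
\[
X_i=X_1+\cX_Y(\theta_1,Y_1)(Y_i-Y_1)+(\theta_i-\theta_1)
+O(\varepsilon_0\Delta).
\]
The alternating sums of the $X_i$ and of the $Y_i$ vanish, so
$|\Phi_1-\Phi_2+\Phi_3-\Phi_4|\le\Delta/4$. Some side has $\Phi$-length at
least $\Delta/2$, and the opposite side then has length at least
$\Delta/4$. By symmetry we may restrict \eqref{eq:quad} to
\[
\Sigma=\{|\Phi_1-\Phi_2|\ge\Delta/4,\ |\Phi_4-\Phi_3|\ge\Delta/4\}.
\]
We claim that the set in \eqref{eq:diff} has area $O(AB\kappa_2)$.

Work in the patch coordinates. Put $r=|\Phi_1-\Phi_2|>0$ and
$f(w)=\psi(w+v)-\psi(w)$, and let $(\theta,Y)$ and $(\theta',Y')$ be the
coordinates of $w$ and $w+v$. On the set in question,
\[
|\Phi(w)-\Phi_1|\le4r,\qquad
\max\{|\theta'-\theta|,h^{1/2}|Y'-Y|\}\ge r/4,\qquad|f-c|\le8L.
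\]
Where $|\theta'-\theta|\ge h^{1/2}|Y'-Y|$, we have
$|f_X|=|\theta'-\theta|\ge r/4$, and $Y$ ranges over an interval of length
$8rh^{-1/2}$. By Lemma~\ref{lem:sub}, this part has area $O(Lh^{-1/2})$.

On the remaining part, differentiate $f$ in $Y$ with $\theta$ fixed. Since
$\cX_Y=-G_\theta$, the derivative is
\[
\big[G(\theta',Y')-G(\theta',Y)\big]
+\big[G(\theta',Y)-G(\theta,Y)-G_\theta(\theta,Y)(\theta'-\theta)\big].
\]
By \eqref{eq:leg}, the first bracket has modulus at least
$\frac34h|Y'-Y|$, and the second at most
$C\varepsilon_0|\theta'-\theta|^2\le C\varepsilon_0h|Y'-Y|^2$. The
derivative thus has modulus at least $\frac12h|Y'-Y|\ge h^{1/2}r/8$. As
$\theta$ ranges over an interval of length $8r$ and $\cX_\theta\sim1$,
this part also has area $O(Lh^{-1/2})$. The claim follows.

\smallskip
\noindent\textbf{Step 4: the sections in the second pairing.}
If $\alpha\le L$, all sections have length at most $2A=2A\kappa_1$, and
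\eqref{eq:LK} follows from Step~3 and Lemma~\ref{lem:mixed}. Otherwise put
$\delta=(\alpha L)^{1/2}$, and let $u_j$ be the projection of $u$ to the
set where $j\delta\le\partial_1\psi<(j+1)\delta$. This set has sections of
length $O(A\delta/\alpha)=O(A\kappa_1)$. Hence \eqref{eq:LK} holds for
each $u_j$, by the same argument.

For $u$ itself, consider first the quadruples in which $\partial_1\psi$
changes by at least $\delta$ along all four sides. This condition is
symmetric, so we may add it to $\Sigma$. Then $|\partial_1f|\ge\delta$ on
the set in \eqref{eq:diff}, whose sections therefore have length
$O(AL/\delta)=O(A\kappa_1)$. These quadruples contribute
$O(LK\norm u_2^4)$. By positivity, the others contribute at most
\[
4\sum_{|j-j'|\le1}\int u_j\overline{u_{j'}}|u|^2
\le12\norm u_4^2\sum_j\norm{u_j}_4^2
\lesssim\norm u_4^2(LK)^{1/2}\norm u_2^2.
\]
Since $\norm u_4<\infty$, the two bounds imply \eqref{eq:LK}.
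\end{proof}

\subsection{Completion of the proofs}
Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[0,1]$ and
$\widehat\chi$ supported in $[-1,1]$.

\begin{proof}[Proof of Theorem~\ref{thm:str}]
Apply Proposition~\ref{prop:patches} with the factors of $\omega$ as the
$g_j$. Then apply \eqref{eq:local}, with $L=1/T$, to the positive function
whose Fourier transform is the modulus of that of
$\chi(t/T)U(t)\omega(D)f$. This gives
\begin{equation}\label{eq:sumE}
\norm{U(t)\omega(D)f}_{L^4([0,T]\times\R\times\T)}^2
\lesssim\sum_E\big(T|R_{E,1/T}|\big)^{1/2}
\norm{\omega\widehat f}_{L^2(E)}^2.
\end{equation}
By \eqref{eq:const}, $\sup_E\omega\lesssim\inf_{E^*}\omega$, which proves
the upper bound for $p=4$. For $2<p<4$, put $\vartheta=2-4/p$. Interpolate
with change of measure between the $L^4$ bound for the weight
$\omega^{1/\vartheta}$ and the identity
$\norm{U(t)f}_{L^2([0,T]\times\R\times\T)}=T^{1/2}\norm f_2$.

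Conversely, let $R$ be as in \eqref{eq:box}, with $\inf_R\omega>0$ and
$|\phi-\ell|\le1/T$ on $R$. Write $\nabla\ell=(v_1,v_2)$, and take
$\widehat f=\omega^{-1}\one_R$. Then $|U(t)\omega(D)f|\gtrsim|R|$ when
\[
0\le t\le\frac T4,\qquad|x+tv_1|\le\frac1{4A},\qquad
\dist\big(y+tv_2+\sigma(x+tv_1),2\pi\Z\big)\le\frac1{4(1+B)}.
\]
This set has measure $\gtrsim T/|R|$, and
$\norm f_2\lesssim|R|^{1/2}/\inf_R\omega$. The lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
For the lower bound take $\widehat f=m\one_{P\cap\{m\le N\}}$ and
$F=m\widehat f$. The support of $F*F$ has measure at most $8|P|$, so
\[
\norm{F*F}_2^2\ge\frac{\norm F_1^4}{8|P|}=\frac{\norm f_2^8}{8|P|}.
\]
Letting $N\to\infty$ gives $\norm{m(D)}\gtrsim\mathcal K(m)$.

We turn to the upper bound. Apply Lemma~\ref{lem:prep} and a cylindrical
cell decomposition, and discard the cells that are graphs over the
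$z$-plane. By the triangle inequality and the monotonicity of both sides
of \eqref{eq:mult}, we may assume that
\[
m(\tau,z)=\omega(z)\,s^\beta\,\one_{\{L_-(z)<s<L_+(z)\}},
\qquad s=\pm(\tau-\phi(z)).
\]
Here $\omega$ is a weight, $\beta=O(1)$, $L_-\ge0$, and all functions have
bounded complexity, with $L_+\equiv\infty$ allowed. Where $L_+<4L_-$ we
have $s\sim L_-$. On that part we replace $(\phi,\omega,\beta,L_-,L_+)$ by
$(\phi\pm L_-,\omega L_-^\beta,0,0,L_+-L_-)$. We may therefore also assume
$L_+\ge4L_-$.

Apply Proposition~\ref{prop:patches} to $\phi$, the factors of $\omega$,
$L_-$, and $L_+$ if it is finite. By decoupling, it suffices to estimate
$u=m(D)f$ when $f=f_E$ for one $E$. For $L\in2^\Z$, let $u_L,f_L$ be the
projections to $\{L/2<s\le L\}$. We may assume that only finitely many are
nonzero. Put
\[
\nu_L=L^{1/2}\sup\{m(\tau,z):z\in E^*,\ L/2<s\le L\},\qquad
W_L=\sum_{L'\le L}\nu_{L'}^2,
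\]
so that $L^{1/2}\norm{u_L}_2\le\nu_L\norm{f_L}_2$.

Suppose that $\nu_L>0$ and $z\in E^*$. By \eqref{eq:const},
$L_-(z)\le1.1L$ and $L_+(z)\ge L/2.2$. Since $L_+\ge4L_-$, the interval
$(L_-(z),L_+(z))$ meets $[L/8,4L]$ in a set of length $\gtrsim L$. Hence
\[
\nu_L^2\lesssim\int_{L/8\le s\le4L}m(\tau,z)^2\,d\tau,
\qquad\text{and so}\qquad
W_L\lesssim\int_{|\tau-\phi(z)|\le4L}m(\tau,z)^2\,d\tau.
\]
Integrate over $z\in R_{E,L}$. By flatness, the region of integration lies
in a box of measure $10L|R_{E,L}|$. We obtain
\begin{equation}\label{eq:test}
\big(|R_{E,L}|/L\big)^{1/2}W_L\lesssim\mathcal K(m)^2.
\end{equation}

Next let $v,v'$ have Fourier support in $\{z\in E,\ |\tau-\phi|\le L\}$,
and put $\chi_j(t)=\chi(Lt-j)$. By \eqref{eq:local},
\[
\norm{vv'}_2^2\le\sum_{j\in\Z}\norm{\chi_jv}_4^2\norm{\chi_jv'}_4^2
\lesssim L|R_{E,L}|\sum_j\norm{\chi_jv}_2^2\norm{\chi_jv'}_2^2
\lesssim|R_{E,L}|\,\norm v_2^2\norm{v'}_{L^\infty_tL^2}^2.
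\]
Apply this to each term of $u^2=\sum_Lu_L(u_L+2u_{<L})$. Using
$\norm{u_{L'}}_{L^\infty_tL^2}\lesssim(L')^{1/2}\norm{u_{L'}}_2$ and
\eqref{eq:test}, we find
\[
\norm u_4^2\lesssim\mathcal K(m)^2\sum_{L:\,\nu_L>0}\norm{f_L}_2\,
\frac{\nu_L}{W_L}\sum_{L'\le L}\nu_{L'}\norm{f_{L'}}_2.
\]
The weighted Hardy inequality \cite[Chapter IX]{HLP} states that
\[
\sum_L\nu_L^2\Big(\frac1{W_L}\sum_{L'\le L}\nu_{L'}^2x_{L'}\Big)^2
\le4\sum_L\nu_L^2x_L^2\qquad(x_L\ge0).
\]
Taking $x_L=\norm{f_L}_2/\nu_L$ and applying Cauchy--Schwarz gives
$\norm u_4\lesssim\mathcal K(m)\norm f_2$.
\end{proof}

\section{Proof of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:gen}]
(a) By Theorem~\ref{thm:str}, \eqref{eq:str} holds if and only if
\[
\Psi_s(R)=A(1+B)\inf_{z\in R}\langle z\rangle^{-4s}
\]
is bounded on $1$-flat parallelograms. If $k_0$ is allowed to be real in
\eqref{eq:box}, these form a semi-algebraic family. We use Miller's theorem
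\cite{Mi}: the real field with all real power functions is o-minimal, and
each definable function of one variable is eventually zero or asymptotic
to $ct^r$ with $c\ne0$.

Suppose that \eqref{eq:str} fails for $s_0$. Let $H(k_0)$ be the supremum
of $\Psi_{s_0}$ over the members of the family with given $k_0$. Either
$H(k)=\infty$ for some integer $k$, or, by o-minimality,
$H(\pm t)\to\infty$ as $t\to\infty$ for one choice of sign. Definable
choice \cite[Chapter 6]{vdD} gives a definable curve $R(t)$ in the family,
with $k_0=k$ or $k_0=\pm t$ respectively, along which
$\Psi_{s_0}\to\infty$. For large $t$ we then have
$\Psi_{s_0}(R(t))\ge t^c$ and $\sup_{R(t)}\langle z\rangle\le t^C$, with
$c,C>0$. Taking $t$ to be an integer, we see that \eqref{eq:str} also
fails for $s_0+c/(8C)$.

(b) This follows from \eqref{eq:size} and \eqref{eq:sumE}.

(c) Let $R$ be $1$-flat, and let $\Gamma_0(w)=(Aw_1+\sigma Bw_2,Bw_2)$. By
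equivalence of norms on polynomials, $\phi_d\circ\Gamma_0$ has bounded
coefficients. The coefficient of $w_1^d$ is $\phi_d(1,0)A^d$, so $A$ is
bounded. If $AB$ were unbounded, then $0$ would lie in the closure of the
$SL_2$-orbit of $\phi_d$. By Hilbert's criterion \cite[Chapter 4]{MFK},
$\phi_d$ would have a linear factor of multiplicity greater than $d/2$.
This factor would be real, since its conjugate has the same multiplicity.
Thus $|R|$ is bounded, and Theorem~\ref{thm:str} applies.

Conversely, let $\phi=\phi_d$. If $\phi(1,0)=0$, all segments of the row
$k=0$ are flat. If $\ell^j$ divides $\phi$, where $\ell$ is linear and
$j>d/2$, then $|\phi|\le1$ on
$\{|z|\le N,\ |\ell(z)|\le cN^{1-d/j}\}$ for a small $c$. This symmetric
convex set has area $\sim N^{2-d/j}\to\infty$, and it contains a
parallelogram centred at $0$ of comparable area.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ZK}]
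Take $m=\langle z\rangle^{-s}\langle\tau-\phi\rangle^{-b}$. The three
conditions are necessary, as one sees by testing \eqref{eq:mult} on
\[
\{\eta=k,\ |\xi|\le1,\ |\tau-k^2\xi|\le1\},\quad
\{\eta=0,\ |\xi|\le1,\ |\tau|\le L\},\quad
\{|\xi|,|\eta|\le N,\ |\tau|\le N^3\}.
\]
For sufficiency we may assume $s+3b=5/4$ and $0\le s\le1/2$. For dyadic
$N\ge1$, the sets $\Omega_N=\{N\le\max(1,|\xi|,|\eta|)<2N\}$ decouple by
Lemma~\ref{lem:lac}, so we fix $N$. Let $\kappa(L)\lesssim N^2$ be the
supremum of $|R|$ over $L$-flat $R\subset\Omega_N$.
Propositions~\ref{prop:patches} and \ref{prop:local}, with
$g_1=\one_{\Omega_N}$, give
$\norm u_4\lesssim(L\kappa(L))^{1/4}\norm u_2$ when $\widehat u$ is
supported in $S(\Omega_N,L)$. We claim that
\begin{equation}\label{eq:ZKflat}
\kappa(L)\lesssim L^{1/3}+L^{5/6}N^{-1/2}\qquad(1\le L\lesssim N^3).
\end{equation}

We may assume $N\ge2$ and $L\le N^3$. Flatness on the central row gives
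$A\lesssim L^{1/3}$, so it suffices to bound $|R|_{\R^2}$ by the second
term. As in \cite{BHWY}, put $z^\pm=\sqrt3\,\xi\pm\eta$, so that
$6\sqrt3\,\phi=(z^+)^3+(z^-)^3$. Let $z_0$ be the centre of $R$, and assume
by symmetry that $|z_0^+|\ge|z_0^-|$. Then $|z_0^+|\ge N$. For
$z_0+v\in R$, the quadratic and cubic Taylor terms satisfy
\[
|z_0^+(v^+)^2+z_0^-(v^-)^2|\lesssim L,\qquad|(v^+)^3+(v^-)^3|\lesssim L.
\]
Taking the determinant of the quadratic form, we get
$|z_0^+z_0^-|^{1/2}|R|_{\R^2}\lesssim L$. This suffices if
$|z_0^-|\ge L^{1/3}/8$. Otherwise $|v^-|\lesssim L^{1/3}$, by the first
inequality if $|v^-|\le2|v^+|$ and by the second if not. The first
inequality then gives $|v^+|\lesssim(L/N)^{1/2}$, and \eqref{eq:ZKflat}
follows.

On $\{|\tau|\le100N^3\}$, decompose according to
$\langle\tau-\phi\rangle\sim L\lesssim N^3$. By \eqref{eq:ZKflat},
\[
N^{-s}L^{-b}(L\kappa(L))^{1/4}\lesssim L^{-1/12}+(L/N^3)^{1/24},
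\]
which has bounded sum over dyadic $L$. On $\{|\tau|>100N^3\}$ we have
$|\tau-\phi|\sim|\tau|$. The pieces $|\tau|\sim L$ decouple by
Lemma~\ref{lem:lac}, and
$N^{-s}L^{-b}(LN^2)^{1/4}=(N^3/L)^{b-1/4}\lesssim1$.
\end{proof}

\end{document}
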